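\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Nonlocal obstacle problems with rough kernels]{Nonlocal obstacle problems with rough kernels:\\ optimal regularity of free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem for symmetric stable operators whose kernels are comparable to $|y|^{-n-2s}$ but merely measurable. Near regular points the free boundary was known to be $C^{1,\gamma}$. We prove that it is $C^\sigma$ for every $\sigma<2+2s$, and for every $\sigma<2+2s+\theta$ when the kernel is $C^\theta$ on the sphere.

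We also show that the exponent $2+2s+\theta$ is optimal for all $n\geq2$, $s\in(0,1)$ and $\theta\geq0$. In particular, a smooth obstacle need not give a smooth regular free boundary. The proof combines a hodograph formula for the operator, a smoothing of the kernel that depends on the scale, and an $L^1$ estimate for increments of the Hessian which holds across singular points.
\end{abstract}

\maketitle

\section{Introduction}

Optimal stopping of jump processes, and equilibrium measures of long-range interaction energies, lead to the obstacle problem
\begin{equation}\label{OP}
\min\{Lu,\,u-\varphi\}=0\quad\text{in }\R^n,\qquad u(x)\to0\quad\text{as }|x|\to\infty;
\end{equation}
see \cite[Chapter 4]{FR24}. Here $n\geq2$, and
$$Lu(x)=p.v.\int_{\R^n}\big(u(x)-u(x+y)\big)K(y)\,dy,$$
where for some $s\in(0,1)$ and $0<\lambda\leq\Lambda$
\begin{equation}\label{K}
K\text{ is even and homogeneous of degree }-n-2s,\qquad\lambda\leq K\leq\Lambda\ \text{ on }\Sp.
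\end{equation}
We call $\varphi$ a \emph{smooth obstacle} if $\varphi\in C^\infty(\R^n)$ and $D^k\varphi\to0$ at infinity for every $k\geq0$. This includes all $\varphi\in C_c^\infty(\R^n)$.

The central question is the regularity of the free boundary $\Gamma=\partial\{u>\varphi\}$. A point $z\in\Gamma$ is \emph{regular} if $\limsup_{r\to0}r^{-1-s}\sup_{B_r(z)}(u-\varphi)>0$. For the fractional Laplacian the theory has three parts:
\begin{itemize}
\item[(a)] at points which are not regular, $u-\varphi$ vanishes to a higher order;
\item[(b)] around a regular point, $\Gamma$ is a $C^{1,\gamma}$ hypersurface;
\item[(c)] this hypersurface is in fact $C^\infty$.
\end{itemize}
See \cite{ACS08,CSS08} for (a) and (b), and \cite{KPS15,DS16,JN17,KRS19} for (c).

Caffarelli, Ros-Oton and Serra \cite{CRS17} proved (a) and (b), with any $\gamma<s$, for \emph{every} kernel \eqref{K}; see also \cite{FRS23,RW23}. Part (c) has been obtained only for smooth kernels. It is due to Abatangelo and Ros-Oton \cite{AR20}, and another proof is in \cite{BRW25}. Kukuljan \cite{K21} extended it to operators with a subcritical drift, for irrational $s$. Svinger and Weidner \cite{SW26} recently settled the parabolic problem for $s>\frac12$. In \cite{AR20,K21}, about $2\sigma$ derivatives of $K$ are needed to get $\Gamma\in C^\sigma$. For the class \eqref{K} itself, to our knowledge, nothing beyond (b) was known, and neither was it known whether (c) can fail.

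In this paper we find the exact form of (c) in this class.

\begin{theorem}\label{main}
Let $K$ be any measurable kernel satisfying \eqref{K}, let $\varphi$ be a smooth obstacle, and let $u$ solve \eqref{OP}. Then, in a neighbourhood of any regular point,
$$\Gamma\in C^\sigma\quad\text{for every }\sigma<2+2s.$$
If in addition $K\in C^\theta(\Sp)$ for some $\theta>0$, this holds for every $\sigma<2+2s+\theta$.
\end{theorem}

Thus the regular free boundary always has H\"older continuous curvature, and it is $C^3$ when $s>\frac12$. The exponent cannot be improved.

\begin{theorem}\label{sharp}
Let $n\geq2$, $s\in(0,1)$ and $\theta\geq0$. There are a kernel $K\in C^\theta(\Sp)$ satisfying \eqref{K}, a smooth obstacle, and a regular point $z$ of the solution to \eqref{OP}, such that for every $\sigma>2+2s+\theta$ the free boundary is not $C^\sigma$ in any neighbourhood of $z$.
\end{theorem}

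We do not decide the endpoint $\sigma=2+2s+\theta$, and we do not treat drift terms. The obstacle in Theorem \ref{sharp} decays at infinity with all its derivatives, but it does not have compact support.

\subsection{Strategy of the proof}

The proofs in \cite{AR20,K21} expand the derivatives of $w=u-\varphi$ in powers of the distance to $\Gamma$. This requires differentiating the kernel many times, so we proceed differently. From \cite{K21} we keep the idea that one should ask for regularity only in tangential directions.

We use a partial hodograph transform, in the spirit of \cite{KN77}, and define $\psi$ by $w(y',\psi(y))=y_n^{1+s}$. The free boundary is the graph of $\psi(\cdot,0)$. In these variables the equation contains no derivatives of $\psi$. The unknown enters through the differences $\psi(y)-\psi(z)$, inside a primitive of the kernel. We take tangential increments $\Delta_h^N$ of very high order. The linear part is a weighted nonlocal operator of the type used in \cite{BRW25,SW26}, where tangential increments are taken as well.

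To control the nonlinear part, we mollify the portion of $K$ in $\{|y|\approx R\}$ at a length $\ell_R$ which depends on both $R$ and $h$. This resembles symbol smoothing \cite{T91}. We take $\ell_R$ slightly larger than the change of $\psi(y)-\psi(z)$ under a tangential shift by $h$. Then the mollified operator can be linearised. The remaining part of the kernel oscillates, and so it is small when applied to $w$. We obtain, for a fixed $a>0$ and in tangential directions,
$$\psi\in C^\beta\quad\Longrightarrow\quad\psi\in C^{(1-a)\beta+a(2+2s+\theta)-\eps},$$
and Theorem \ref{main} follows by iteration.

The exponent comes from the distant parts of the free boundary. A flat piece of $\Gamma$, seen through a kernel which oscillates across its hyperplane, creates a right-hand side which is only $C^{2+s+\theta}$ across that hyperplane. Where the hyperplane cuts $\Gamma$ again, the free boundary gains $s$ derivatives and no more. A related mechanism limits interior regularity in the Dirichlet problem \cite{RS16,RV16}, and distant singular points limit the regularity in time in \cite{SW26}.

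\subsection{Increments of the Hessian}

A rough kernel does not smooth out distant singularities of $u$. Hence Theorem \ref{main} requires a sharp estimate near \emph{all} free boundary points, including the singular ones, for which no monotonicity formula is available in this class. We prove the following.

\begin{theorem}\label{hessian}
Let $K$ satisfy \eqref{K}, let $\varphi$ be a smooth obstacle, and let $u$ solve \eqref{OP}. Then $D^2u\in L^1_{\rm loc}(\R^n)$, and for every $\gamma\in(0,s)$
$$\int_{B_1(x_0)}|D^2u(x+h)-D^2u(x)|\,dx\leq C|h|^\gamma\qquad\text{for all }x_0,h\in\R^n.$$
\end{theorem}

\subsection{Organization of the paper}

Section 2 fixes the notation and states the known results we use. Theorem \ref{hessian} is proved in Section 3. In Section 4 we introduce the hodograph transform and estimate the linearised operator. Theorem \ref{main} is proved in Section 5 and Theorem \ref{sharp} in Section 6. Two auxiliary lemmas are left to the appendix.

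\section{Notation and preliminaries}

We write $x=(x',x_n)$, $\langle x\rangle=1+|x|$ and $\Delta_hg=g(\cdot+h)-g$. For non-integer $\beta$, $C^\beta$ is the usual H\"older space. We set
$$\sigma_*=2+2s+\theta,$$
with $\theta=0$ when $K$ is only measurable. Constants $C,c>0$ may change from line to line.

Fix an even mollifier $\varrho\geq0$ supported in $B_1$, and put $T_\ell g=g-\varrho_\ell*g$. Up to a sign, $T_\ell^kg$ is an average of increments $\Delta_{h_1}\cdots\Delta_{h_k}g$ with $|h_i|\leq\ell$. The function $g-T_\ell^kg$ is a linear combination of iterated mollifications of $g$.

Fix also a cut-off $\chi(y)=\prod_i\chi_0(y_i)$, where $\chi_0\in C_c^\infty(-2,2)$ is even, $0\leq\chi_0\leq1$, and $\chi_0=1$ on $[-1,1]$. Given $r_0\in(0,1]$, we decompose $K=K_\infty+\sum_RK_R$, where $R$ runs over the numbers $2^{-i}r_0$, $i\geq0$, and
\begin{equation}\label{dyadic}
K_\infty=\big(1-\chi(\cdot/r_0)\big)K,\qquad K_R=\big(\chi(\cdot/R)-\chi(2\,\cdot/R)\big)K.
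\end{equation}

\subsection{Linear equations}

We use the following two results for kernels satisfying \eqref{K}. The first is contained in \cite[Theorem 5.1]{CS11} and \cite{RS16}, see also \cite{FR24}. The second is \cite[Proposition 3.2 and Theorem 1.2]{RS17}.

\begin{lemma}\label{interior}
Let $v$ be bounded and continuous, with $\int|v|\langle x\rangle^{-n-2s}dx\leq1$. If $Lv\leq1$ in $B_1$ in the viscosity sense, then $v\leq C$ in $B_{1/2}$. If $|Lv|\leq1$ in $B_1$, then $\|v\|_{C^b(B_{1/2})}\leq C_b$ for every $b<2s$.
\end{lemma}

\begin{lemma}\label{boundary}
Let $\alpha\in(0,s)$, let $\Omega$ be a $C^{1,\alpha}$ domain, and let $d$ be a regularised distance to $\Omega^c$. Let $|v|\leq1$ in $\R^n$, $v=0$ in $B_1\setminus\Omega$, and $|Lv|\leq d^{\alpha-s}$ in $\Omega\cap B_1$. Then for every $z\in\partial\Omega\cap B_{1/2}$ there is $c_z$ with $|c_z|\leq C$ and
$$|v-c_zd^s|\leq C|x-z|^{s+\alpha}\quad\text{in }B_1.$$
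Moreover, $v/d^s\in C^\alpha(\overline\Omega\cap B_{1/2})$.
\end{lemma}

\subsection{The obstacle problem}

From now on
$$w=u-\varphi,\quad f=-L\varphi,\quad\Omega=\{w>0\},\quad Z=\{w=0\},\quad d=\dist(\cdot,Z),$$
and $w_n=\partial_nw$. All derivatives of $f$ are bounded. By \cite{CRS17} and \cite[Corollary 1.5]{FRS23},
\begin{equation}\label{basic}
\|w\|_{C^{1+s}(\R^n)}\leq C,\qquad D^2w\geq-C\,{\rm Id},
\end{equation}
where $C$ depends only on $n,s,\lambda,\Lambda$ and $\|\varphi\|_{C^4}$. In particular $\min\{Lw-f,w\}=0$ holds pointwise. If $\varphi\in C_c^\infty$, then by \cite[Theorem 1.3]{RW23} at every $z\in\Gamma$ there are $c_z\geq0$ and $\nu_z\in\Sp$ with
\begin{equation}\label{expansion}
\big|w(x)-c_z((x-z)\cdot\nu_z)_+^{1+s}\big|\leq C|x-z|^{1+s+\alpha_0}\quad\text{in }B_1(z).
\end{equation}
Here $\alpha_0=\frac12\min\{s,1-s\}$, and $C$ has the same dependence as before.

We also need a local statement.

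\begin{lemma}\label{growth}
Let $v\in C^{1+s}(\R^n)$ satisfy $v\geq0$, $|\nabla v|\leq1$ and $0\in\partial\{v>0\}$. Assume that in $B_1$ we have $D^2v\geq-{\rm Id}$ and $\min\{Lv-g,v\}=0$, with $|\nabla g|\leq1$. Then $|\nabla v(x)|\leq C|x|^s$, with $C$ depending only on $n,s,\lambda,\Lambda$. If $0$ is a regular point, then $\partial\{v>0\}$ is $C^{1,a}$ near $0$ for some $a>0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.2]{FRS23} there is $\eta\in(0,1)$ with the following property. Let $\tilde v\geq0$ have $0$ as a free boundary point. Assume that $D^2\tilde v\geq-\eta\,{\rm Id}$ and $\min\{L\tilde v-\tilde g,\tilde v\}=0$ in $B_{1/\eta}$, with $|\nabla\tilde g|\leq\eta$. Assume also that $\|\nabla\tilde v\|_{L^\infty(B_R)}\leq R^{s+\alpha_0}$ for $R\geq1$, with equality at $R=1$. Then $|\nabla\tilde v|\leq C|x|^s$ in $B_1$, and the free boundary is $C^{1,a}$ near $0$.

If $\|\nabla v\|_{L^\infty(B_r)}\leq\eta^{-1}r^{s+\alpha_0}$ for all $r>0$, the estimate holds and $0$ is not regular. Otherwise let $r$ be the largest radius at which equality holds. Then $r\leq\eta$, and the quoted result applies to $\tilde v=\eta\,r^{-1-s-\alpha_0}v(r\,\cdot)$.
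\end{proof}

Since $L\nabla w=\nabla f$ in $\Omega$, Lemmas \ref{growth} and \ref{boundary} give the description of regular points from \cite{CRS17}. Near such a point, for some $a\in(0,s)$,
\begin{equation}\label{regular}
\Gamma\in C^{1,a},\qquad\nabla w/d^s\in C^a(\overline\Omega),
\end{equation}
and on $\Gamma$ the vector $\nabla w/d^s$ is a positive multiple of the inner normal $\nu$ of $\Omega$.

\section{The Hessian near the contact set}

In this section we prove Theorem \ref{hessian}. By \eqref{basic}, $D^2w$ is a measure and
\begin{equation}\label{morrey}
|D^2w|(B_r(x))\leq Cr^{n-1+s}\qquad\text{for }r\leq1.
\end{equation}
For $\rho\in(0,1]$ and $r>0$ define
$$M(x,\rho)=\rho^{2s}\Big(1+\int\frac{d|D^2w|(y)}{(\rho+|x-y|)^{n+2s}}\Big),\qquad m(r)=\sup_{x_0}|D^2w|\big(B_1(x_0)\cap\{d<r\}\big).$$
The function $m$ is bounded and nondecreasing, and $M(x,\rho)\leq C\rho^{s-1}$. A dyadic decomposition and Fubini's theorem give
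\begin{equation}\label{fubini}
\int_{B_3(x_0)\cap\{d<4\rho\}}M(x,\rho)\,dx\leq C\rho^{2s}+C\sum_{k\geq0}2^{-2sk}m(2^k\rho).
\end{equation}
Applying Lemma \ref{interior} to second incremental quotients of $w$, we get
\begin{equation}\label{intHess}
\|D^2w\|_{L^\infty(B_\rho(x))}+\rho^s[D^2w]_{C^s(B_\rho(x))}\leq CM(x,\rho)\qquad\text{if }d(x)\geq2\rho.
\end{equation}

Given $e\in\Sp$ and $t>0$, we write
$$W(x)=\frac{w(x+te)+w(x-te)-2w(x)}{t^2}.$$
If $W(x)<0$ then $w(x)>0$. Since $Lw\geq f$ everywhere, with equality in $\Omega$,
\begin{equation}\label{sub}
L(-W)\leq\|D^2f\|_{L^\infty}\quad\text{in }\{W<0\}.
\end{equation}

We start with a version of the optimal regularity which is relative to the local size of the Hessian.

\begin{lemma}\label{relative}
If $z\in Z$ and $\rho\leq1$, then $|\nabla w|\leq C\rho^{1-s}M(z,\rho)\,d^s$ in $B_{5\rho}(z)$.
\end{lemma}

\begin{proof}
Replace $w$ by $w(z+\rho\,\cdot)/(\rho^2M(z,\rho))$, and rescale $f$ accordingly. Then $z=0$, $\rho=1$, $|D^2f|\leq C$ and $\int\langle x\rangle^{-n-2s}d|D^2w|\leq1$. We may assume that $w\not\equiv0$ in $B_5$.

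By \eqref{sub}, $LW_-\leq C$ in the viscosity sense. Lemma \ref{interior} gives, as $t\to0$, that $D^2w\geq-C\,{\rm Id}$ in $B_{20}$. By Poincar\'e's inequality, $w$ is at bounded $L^1(B_{20})$ distance from an affine function. By semiconvexity, it is then at bounded distance from it in the Lipschitz norm of $B_{18}$. As $w(0)=0$ and $\nabla w(0)=0$, we obtain $w+|\nabla w|\leq C$ in $B_{18}$.

Let $\zeta\in C_c^\infty(B_{17})$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ in $B_{16}$. Then $v=\zeta w$ solves $\min\{Lv-g,v\}=0$ in $B_{15}$, where
$$g=f+K*((1-\zeta)w),\qquad|D^2g|\leq C\ \text{ in }B_{15}.$$
Testing $g\leq Lv$ with translates of $\varrho$ gives $g\leq C$ in $B_{14}$. Next take a smooth $\zeta_1\geq0$ which vanishes in $B_5$ and equals $1$ outside $B_6$. The function $v-\|v\|_{L^\infty}\zeta_1$ has a positive maximum at some $\bar x\in B_6$, and there $g(\bar x)=Lv(\bar x)\geq-C$. These three bounds on $g$ imply $|\nabla g|\leq C$ in $B_{15}$. We conclude by applying Lemma \ref{growth} to $v/C$ at the free boundary points in $B_{10}$.
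\end{proof}

The next lemma is the main step. It uses the extra positive term in the nonlocal Caccioppoli inequality, first exploited in \cite{CCV11}.

\begin{lemma}\label{decay}
For $\tau\in(0,1)$ and $\rho\leq1$ we have
$$m(\tau\rho)\leq C\tau^s\sum_{k\geq0}2^{-2sk}m(2^k\rho)+C_\tau\rho^s,$$
where $C$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
Fix $x_0$ and $e$, put $r=\tau\rho$, and let $t\leq r$. Note that $W=\partial_{ee}w^t$, where
$$w^t(x)=\int_{-1}^1(1-|\xi|)\,w(x+t\xi e)\,d\xi\geq0.$$
Let $\{z_i\}$ be a maximal $\rho$-separated subset of $Z\cap B_2(x_0)$. It has at most $C\rho^{-n}$ points. The balls $B^i=B_{4\rho}(z_i)$ have bounded overlap and cover $B_1(x_0)\cap\{d<r\}$. Set $M_i=M(z_i,\rho)$ and
$$\cE_i=\iint_{B^i\times B^i}\Big(\big(W_-(x)-W_-(y)\big)^2+W_-(x)W_+(y)\Big)dx\,dy.$$

\emph{Step 1.} Let $\zeta$ be a cut-off equal to $1$ in $B_6(x_0)$. We multiply \eqref{sub} by $\zeta^2W_-$ and integrate. Since $0\leq W_-\leq C$ by \eqref{basic},
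\begin{multline*}
\iint\Big(\tfrac12\big((\zeta W_-)(x)-(\zeta W_-)(y)\big)^2+\zeta^2(x)W_-(x)W_+(y)\Big)K(x-y)\\
\leq C+\tfrac12\iint W_-(x)W_-(y)\big(\zeta(x)-\zeta(y)\big)^2K(x-y)\leq C.
\end{multline*}
Hence $\sum_i\cE_i\leq C\rho^{n+2s}$, and by the Cauchy--Schwarz inequality $\sum_i\cE_i^{1/2}\leq C\rho^s$.

\emph{Step 2.} We estimate $A_i=\int_{B^i}W_-$. For $x\in B_r(z_i)$, Lemma \ref{relative} gives
$$\int_{-1}^1(1-|\xi|)W(x+\rho\xi e)\,d\xi=\frac{w^t(x+\rho e)+w^t(x-\rho e)-2w^t(x)}{\rho^2}\geq-C\tau M_i.$$
Averaging in $x$, we find a probability density $p\leq|B_r|^{-1}$ on $B^i$ with $\int W_-p\leq C\tau M_i+\int W_+p$. The number $\int W_-p$ differs from $A_i/|B^i|$ by at most $C_\tau\rho^{-n}\cE_i^{1/2}$. Therefore
$$A_i\leq C\tau\rho^nM_i+C_\tau\cE_i^{1/2}+C_\tau\int_{B^i}W_+.$$
As $A_i\int_{B^i}W_+\leq\cE_i$, one of these two factors is at most $\cE_i^{1/2}$. In both cases
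$$A_i\leq C\tau\rho^nM_i+C_\tau\cE_i^{1/2}.$$

\emph{Step 3.} On a line parallel to $e$, let $I$ be the convex hull of its intersection with $B^i\cap\{d<r\}$. At the endpoints of $I$ we have $|\partial_ew^t|\leq C\rho\tau^sM_i$, by Lemma \ref{relative}. So
$$\int_I|W|=\int_I\partial_{ee}w^t+2\int_IW_-\leq C\rho\tau^sM_i+2\int_IW_-.$$
We integrate over the lines, sum in $i$, and use Steps 1 and 2:
$$\int_{B_1(x_0)\cap\{d<r\}}|W|\leq C\tau^s\sum_i\rho^nM_i+C_\tau\rho^s.$$
The balls $B_{\rho/2}(z_i)$ are disjoint, so $\sum_i\rho^nM_i$ is controlled by \eqref{fubini}. Now let $t\to0$, using the lower semicontinuity of the total variation on open sets. Finally, sum over finitely many directions $e$ for which the $\partial_{ee}w$ determine $D^2w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hessian}]
Let $A_\eps=\sup_{r\geq\eps}r^{-\gamma}m(r)<\infty$. We use Lemma \ref{decay} for $r\leq\tau$, and the boundedness of $m$ for $r>\tau$, to get $A_\eps\leq C\tau^{s-\gamma}A_\eps+C_\tau$. Choosing $\tau$ small, we deduce $m(r)\leq Cr^\gamma$. In particular $|D^2w|(Z)=0$, and so $D^2w\in L^1_{\rm loc}$.

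It is enough to consider small $h$. The integral of $|\Delta_hD^2w|$ over $B_1(x_0)\cap\{d<4|h|\}$ is at most $Cm(5|h|)$. For $\rho=2^k|h|\leq1$, $k\geq1$, the region $\{2\rho\leq d<4\rho\}$ contributes at most $C(|h|/\rho)^s\rho^\gamma$, by \eqref{intHess} and \eqref{fubini}. The remaining region contributes $C|h|^s$. The sum is at most $C|h|^\gamma$.
\end{proof}

Near a regular point we also need a scale invariant form of the estimate. By \eqref{intHess} we have $|D^2w|\leq Cd^{s-1}$, and $|\Delta_hD^2w|\leq C|h|^s/d$ where $d\geq4|h|$. As $\Gamma$ is a Lipschitz graph there, integration gives
\begin{equation}\label{local}
\int_{B_R(x)}|\Delta_hD^2w|\leq CR^{n-1}|h|^s\log\frac{2R}{|h|}\leq CR^{n-1+s}\Big(\frac{|h|}R\Big)^\gamma
\end{equation}
for $|h|\leq R$, all $\gamma\in(0,s)$, and all balls in a fixed neighbourhood of the point.

\section{Linear equations in hodograph coordinates}

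Let $0$ be a regular point whose normal satisfies $\nu_n>0$. Near $0$ we have $\Omega=\{x_n>\psi_0(x')\}$. By \eqref{regular}, $\nabla w/(x_n-\psi_0)^s$ is $C^a$ up to $\Gamma$, and its last component is positive. Integrating in $x_n$, we see that $w/(x_n-\psi_0)^{1+s}$ is positive and $C^a$ too. Hence $w^{1/(1+s)}$ is $C^{1,a}$ up to $\Gamma$, with positive $x_n$ derivative.

On the closure of a small half-cube $Q_{\bar r}=(-\bar r,\bar r)^{n-1}\times(0,\bar r)$ we can therefore define $\psi$ and $\Psi$ by
$$\Psi(y)=(y',\psi(y)),\qquad w(\Psi(y))=y_n^{1+s},\qquad\psi(\cdot,0)=\psi_0.$$
Using also \eqref{intHess}, we have
\begin{equation}\label{psi}
\psi\in C^{1,a}(\overline{Q_{\bar r}})\cap C^{2+s}_{\rm loc}(Q_{\bar r}),\qquad\partial_n\psi\geq c,\qquad|D^2\psi|\leq C/y_n.
\end{equation}
The map $\Psi$ is bi-Lipschitz, $d\circ\Psi$ is comparable to $y_n$, and under $x=\Psi(y)$
$$w_n(x)\,dx=\omega(y)\,dy,\qquad\omega(y)=(1+s)y_n^s.$$
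We regard functions of $y$ as functions of $x$ when convenient.

We write $Q_r\prec Q_{r'}$ if $r<r'<\bar r$. Whenever half-cubes $Q^1\prec Q^2\prec\cdots$ are given, we take $r_0$ in \eqref{dyadic} small compared with the gaps between them. Constants may depend on these choices.

Fix
\begin{equation}\label{alpha}
0<\alpha<\min\{a,s,1-s\}.
\end{equation}
With $D_{y,z}=|y-z|+y_n+z_n$, define
$$\|v\|_{X(Q)}=\|v\|_{L^\infty(Q)}+\sup_{y,z\in Q}\frac{D_{y,z}^s\,|v(y)-v(z)|}{|y-z|^{s+\alpha}},\qquad\|g\|_{Y(Q)}=\sup r^{s-\alpha-n}\Big|\int g\zeta\Big|.$$
The last supremum is over all balls $B_{2r}(\bar y)\subset Q$ and all Lipschitz $\zeta$ supported in $B_r(\bar y)$ with $|\nabla\zeta|\leq1/r$. We call these \emph{test functions of scale $r$}.

The $X$ norm controls the $C^\alpha$ norm and is controlled by the Lipschitz norm. The $Y$ norm is an interior $C^{\alpha-s}$ norm, and $\|g\|_Y\leq C\|g\|_{L^\infty}$. Both are invariant under horizontal translations. By \eqref{psi}, the Jacobian of $\Psi$ has gradient at most $C/r$ on the support of a test function of scale $r$. So, up to constants and a partition of unity, we may test in either of the variables $x$ and $y$.

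We record two ways to bound the $Y$ norm.

\begin{lemma}\label{Y}
Let $Q^2\prec Q^3$.
\begin{itemize}
\item[(i)] If $|G|\leq1$ within distance $\ell$ of $\Psi(Q^2)$, then $\|(T_\ell G)\circ\Psi\|_{Y(Q^2)}\leq C\ell^{s-\alpha}$.
\item[(ii)] Let $E_R(y,z)$ be antisymmetric on $Q^3\times Q^3$, vanish unless $cR\leq|y-z|\leq CR$, and satisfy $|E_R|\leq R^{\alpha-s-n}D_{y,z}^{-s}$. Put $g_R(y)=\int E_R(y,z)\omega(z)\,dz$. Then $\|\sum_Rg_R\|_{Y(Q^2)}\leq C$. If also $|g_R|\leq\eps R^{\alpha-s}$ in $Q^2$, the bound improves to $C\eps^{1-s}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be a test function of scale $r$. In (i) we change variables and move $T_\ell$ onto the test function. This gives the bound $Cr^n\min\{1,\ell/r\}\leq Cr^n(\ell/r)^{s-\alpha}$.

In (ii) we always have $|g_R|\leq CR^{\alpha-s}$, since $\omega(z)\leq CD_{y,z}^s$. So we may assume that the additional hypothesis holds with $\eps\leq C$. By antisymmetry,
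$$\int g_R\zeta=\frac12\iint E_R(y,z)\big(\zeta(y)\omega(z)-\zeta(z)\omega(y)\big)\,dy\,dz.$$
When $R/r$ is small, the bracket is at most $CD_{y,z}^sR/r$. Hence, for all $R$,
$$\Big|\int g_R\zeta\Big|\leq Cr^nR^{\alpha-s}\min\{\eps,R/r\}\leq C\eps^{1-s}r^nR^{\alpha-s}\min\{1,R/r\}^s.$$
As $0<\alpha<s$, the sum over $R$ converges and is at most $C\eps^{1-s}r^{n+\alpha-s}$.
\end{proof}

The linearised operator is
$$\cL v(y)=\sum_R\int K_R\big(\Psi(y)-\Psi(z)\big)\big(v(y)-v(z)\big)\,\omega(z)\,dz.$$
Let $Q^1\prec Q^2\prec Q^3$, and let $v$ be Lipschitz and locally $C^{1+s}$ in $Q^3$. Take a cut-off $\zeta_0$ which equals $1$ within distance $2\sqrt n\,r_0$ of $\Psi(Q^2)$ and vanishes in $\Omega\setminus\Psi(Q^3)$. Put
$$V=\zeta_0\,v\,w_n,$$
extended by zero. Up to the contribution of $K_\infty$, we have $\cL v=LV-vLw_n$. Since $Lw_n=\partial_nf$ in $\Omega$,
\begin{equation}\label{conj}
|LV-\cL v|\leq C\|v\|_{L^\infty(Q^3)}\quad\text{in }\Psi(Q^2).
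\end{equation}

\begin{proposition}\label{linear}
In this setting, $\|v\|_{X(Q^1)}\leq C\big(\|v\|_{L^\infty(Q^3)}+\|\cL v\|_{Y(Q^2)}\big)$.
\end{proposition}

\begin{proof}
Normalise the bracket to be $1$. Then $|V|\leq C$ and $\|LV\|_{Y(Q^2)}\leq C$. Let $\{\zeta_i\}_{i\geq1}$ be a Whitney partition of unity of $\Omega$. Let $\bar\zeta$ be a cut-off which equals $1$ in a neighbourhood $\mathcal O$ of $\overline{\Psi(Q^1)}$, and whose support is at positive distance from $\Omega\setminus\Psi(Q^2)$. Set $g=\sum_i\zeta_i\bar\zeta LV$.

Let $\zeta$ be supported in any ball of $\R^n$ of radius $r\leq1$, with $|\nabla\zeta|\leq1/r$. Boundedly many Whitney cubes of size $d_i\geq r$ meet its support, and each contributes at most $Cr^{n+\alpha-s}$ to $\langle g,\zeta\rangle$. The smaller ones contribute $C\sum d_i^{n+\alpha-s}\leq Cr^{n+\alpha-s}$, because $\Gamma$ is Lipschitz and $s-\alpha<1$. So $g$ is a distribution on $\R^n$ which is bounded in $B^{\alpha-s}_{\infty,\infty}$.

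Thus $(1-\Delta)^{-1}g\in C^{2+\alpha-s}(\R^n)$. By the Schauder estimates of \cite{RS16}, the function $V_0=(1-\Delta)(1+L)^{-1}(1-\Delta)^{-1}g$ satisfies
$$V_0+LV_0=g,\qquad\|V_0\|_{C^{s+\alpha}(\R^n)}\leq C.$$
As in \cite{AuR20}, let $V_1$ be a Whitney extension of $V_0|_Z$; see \cite[Chapter VI]{S70}. It is bounded in $C^{s+\alpha}(\R^n)$ and smooth in $\Omega$, with $|D^2V_1|\leq Cd^{s+\alpha-2}$ near $\Gamma$. Splitting the integral at $|y|=d/2$ gives $|LV_1|\leq Cd^{\alpha-s}$. Hence $V_2=V-V_0+V_1$ vanishes in $Z$, and $|LV_2|=|V_0+LV_1|\leq Cd^{\alpha-s}$ in $\Omega\cap\mathcal O$.

We apply Lemma \ref{boundary} to $V_2$ and to $w_n\geq cd^s$. For each $z\in\Gamma$ close to $\Psi(Q^1)$ we get $b_z$ with $|b_z|\leq C$ and $|V_2-b_zw_n|\leq C|x-z|^{s+\alpha}$. If $z$ is a closest point to $\bar x\in\Omega$, Lemma \ref{interior} then gives $[V_2-b_zw_n]_{C^{s+\alpha}(B_{d(\bar x)/2}(\bar x))}\leq C$. Both bounds hold for $V$ as well, since $V_0-V_1$ is $C^{s+\alpha}$ and vanishes in $Z$. We divide by $w_n$, using $|\nabla w_n|\leq Cd^{s-1}$, and get
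$$|v(x)-b_z|\leq C|x-z|^{s+\alpha}d(x)^{-s},\qquad[v]_{C^{s+\alpha}(B_{d(\bar x)/2}(\bar x))}\leq Cd(\bar x)^{-s}.$$
Evaluating the first bound at a point whose distances to $z$, $z'$ and $\Gamma$ are comparable to $|z-z'|$, we find $|b_z-b_{z'}|\leq C|z-z'|^\alpha$. These three estimates give the bound on the $X$ norm near $\Gamma$. Away from $\Gamma$ it follows from Lemma \ref{interior} applied to $V_2$.
\end{proof}

\section{Higher regularity of the free boundary}

We keep the setting of Section 4. Fix $\gamma\in(0,s)$ and an integer $k\geq\theta+4$, and put
$$\sigma=2+s+\gamma+\theta<\sigma_*.$$

We first estimate the oscillating part of the kernel against $w$. Let $\ell\leq R/(4k)$ and write $T_\ell^{k-1}K_R*w=(T_\ell^{k-4}K_R)*(T_\ell^3w)$. The first factor is bounded by $CR^{-n-2s}(\ell/R)^\theta$. By \eqref{local}, the integral of $|T_\ell^3w|$ over a ball of radius $CR$ is at most $C\ell^2R^{n-1+s}(\ell/R)^\gamma$. Hence, near $0$,
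\begin{equation}\label{near}
|T_\ell^{k-1}K_R*w|\leq C\ell^{\sigma-s}R^{1-\sigma}.
\end{equation}
In the same way, with Theorem \ref{hessian} in place of \eqref{local}, the Lipschitz function
$$F=f+K_\infty*w$$
satisfies
\begin{equation}\label{far}
|T_\ell^{k-1}F|\leq C\ell^{\sigma-s},\qquad|\Delta_h^{k-1}F|\leq C|h|^{\sigma-s}\qquad\text{in }\R^n.
\end{equation}

We say that $\psi\in C^\beta_{\tan}$ if $\psi(\cdot,y_n)$ is $C^\beta$, uniformly in $y_n$, in every $Q_r$ with $r<\bar r$. From now on $h$ is a small horizontal vector.

\begin{proposition}\label{step}
Assume that $\psi\in C^\beta_{\tan}$ with $1\leq\beta<\sigma$. Let $\alpha$ satisfy \eqref{alpha}, let $\kappa\in(0,a)$, let $q\geq\sigma/\kappa$ be an integer, and put
$$\beta'=(1-a)(1-\alpha)\beta+(a-\kappa)(\sigma-\alpha),\qquad\kappa'=\min\{\alpha,\kappa,(a-\kappa)s(1-s)\}.$$
Then for $N'\geq2$, $N\geq qN'$, $Q^1\prec Q^4$ and $|h|$ small,
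$$\|\Delta_h^N\psi\|_{X(Q^1)}\leq C|h|^{\kappa'}\|\Delta_h^{N'}\psi\|_{X(Q^4)}+C|h|^{\beta'},$$
with $C$ independent of $h$.
\end{proposition}

\begin{proof}
Take $Q^1\prec Q^2\prec Q^3\prec Q^4$, and write $t=|h|$, $v=\Delta_h^N\psi$ and $A=\|\Delta_h^{N'}\psi\|_{X(Q^4)}$. As $N>N'$,
\begin{equation}\label{vsmall}
\|v\|_{X(Q^3)}\leq CA,\qquad\|v\|_{L^\infty(Q^3)}\leq Ct^\alpha A.
\end{equation}
By Proposition \ref{linear}, it is enough to prove $\|\cL v\|_{Y(Q^2)}\leq Ct^{\kappa'}A+Ct^{\beta'}$. Note that $\beta'\leq(1-\kappa)(\sigma-\alpha)\leq q\kappa$, because $(1-\alpha)\beta<\sigma-\alpha$.

\emph{Step 1: smoothing the kernel.} Given $y,z\in Q^3$, the points
$$p_j=\Psi(y+jh)-\Psi(z+jh),\qquad0\leq j\leq N,$$
differ only in the last coordinate. Consider $\xi\mapsto\psi(y+\xi)-\psi(z+\xi)$ on a fixed small horizontal ball. Its $C^a$ norm is at most $C|y-z|$, and its $C^\beta$ norm is bounded. By interpolation, its gradient is at most $C|y-z|^{1-1/\beta}$. Therefore
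\begin{equation}\label{shift}
|p_j-p_0|\leq C\min\big\{t^a|y-z|,\ t|y-z|^{1-1/\beta}\big\}.
\end{equation}
Accordingly, we define
$$\ell_R=t^{-\kappa}\min\big\{t^aR,\ tR^{1-1/\beta}\big\},\qquad K_R^\sharp=T_{\ell_R}^kK_R,\qquad J_R=K_R-K_R^\sharp.$$
Since $\ell_R\leq t^{a-\kappa}R$, the even kernels $K_R^\sharp$ and $J_R$ are supported in $\{cR\leq|x|\leq CR\}$. The primitive $\cJ_R(x)=\int_{-\infty}^{x_n}J_R(x',\xi)\,d\xi$ satisfies
\begin{equation}\label{Jder}
|\partial_n^i\cJ_R|\leq CR^{-n-2s}\ell_R^{1-i},\qquad i\geq1.
\end{equation}

\emph{Step 2: the equation for $v$.} Near $0$, the value $w(\bar x)$ is the integral of $(1+s)z_n^s$ over $\{z_n>0:\psi(\bar x',z_n)<\bar x_n\}$. By Fubini's theorem,
\begin{equation}\label{hodograph}
(J_R*w)(\Psi(y))=\int\cJ_R\big(\Psi(y)-\Psi(z)\big)\,\omega(z)\,dz.
\end{equation}
In $\Omega$, the equation $Lw=f$ reads
$$\sum_R\Big(w\int K_R-J_R*w-K_R^\sharp*w\Big)+w\int K_\infty=F.$$
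The series converges uniformly, since $w\in C^{1+s}$. We compose with $\Psi$ and apply $\Delta_h^N$, which annihilates $w\circ\Psi=y_n^{1+s}$. In \eqref{hodograph} at the point $y+jh$ we substitute $z+jh$ for $z$. This gives, in $Q^2$,
\begin{equation}\label{identity}
\cL v=-\sum_R\int E_R(\cdot,z)\,\omega(z)\,dz+\sum_Rg_R-\sum_R\Delta_h^N\big((K_R^\sharp*w)\circ\Psi\big)-\Delta_h^N(F\circ\Psi),
\end{equation}
where
\begin{align*}
E_R(y,z)&=\sum_{j=0}^N(-1)^{N-j}\binom Nj\cJ_R(p_j)-J_R(p_0)\big(v(y)-v(z)\big),\\
g_R(y)&=\int K_R^\sharp(p_0)\big(v(y)-v(z)\big)\,\omega(z)\,dz.
\end{align*}
We estimate the four terms of \eqref{identity} in turn. The estimates also show that each series converges against test functions.

\emph{Step 3: the first term.} The sum $\cJ_R(p)+\cJ_R(-p)$ depends only on $p'$, so $E_R$ is antisymmetric. It vanishes unless the segment spanned by the $p_j$ meets $\supp J_R$. By \eqref{shift}, this forces $cR\leq|y-z|\leq CR$ and $|p_j-p_0|\leq Ct^\kappa\ell_R$. Lemma \ref{chain} in the last variable, together with \eqref{Jder}, gives
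$$|E_R|\leq CR^{-n-2s}\big(t^\kappa AR^{s+\alpha}D_{y,z}^{-s}+t^{q\kappa}R\big)\leq C(t^\kappa A+t^{q\kappa})R^{\alpha-s-n}D_{y,z}^{-s}.$$
By Lemma \ref{Y}(ii), the first term has $Y$ norm at most $C(t^\kappa A+t^{q\kappa})$.

\emph{Step 4: the second term.} The kernel in the definition of $g_R$ is antisymmetric and bounded by $CAR^{\alpha-s-n}D_{y,z}^{-s}$. In the original variables, $g_R(x)=(K_R*T_{\ell_R}^kG)(x)$, where $G=(v(x)-v)w_n$ is extended by zero to $Z$. For $\bar x,\tilde x\in B_{CR}(x)\cap\Omega$,
$$|G(\bar x)-G(\tilde x)|\leq|v(\bar x)-v(\tilde x)|\,w_n(\bar x)+|v(x)-v(\tilde x)|\,|w_n(\bar x)-w_n(\tilde x)|\leq CAR^\alpha|\bar x-\tilde x|^s.$$
If $\bar x\in Z$, the same holds without the first summand. Hence
$$|g_R|\leq CAR^{\alpha-2s}\ell_R^s\leq CA\,t^{(a-\kappa)s}R^{\alpha-s}.$$
By Lemma \ref{Y}(ii), the second term has $Y$ norm at most $Ct^{(a-\kappa)s(1-s)}A$.

\emph{Step 5: the third term.} Here we estimate each translate separately. By \eqref{near} and Lemma \ref{Y}(i), the $Y$ norm is at most
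$$C\sum_R\ell_R^{\sigma-\alpha}R^{1-\sigma}=Ct^{-\kappa(\sigma-\alpha)}\sum_RR^{1-\alpha}\min\big\{t^a,\ tR^{-1/\beta}\big\}^{\sigma-\alpha}.$$
The summand is a positive power of $R$ for $R\leq t^{(1-a)\beta}$. For larger $R$ it is a negative power, since $(1-\alpha)\beta<\sigma-\alpha$. So the sum is controlled by the value at $R=t^{(1-a)\beta}$, and the whole expression is at most $Ct^{\beta'}$.

\emph{Step 6: the last term.} Let $\ell=t^{1-\kappa}$ and $F^\flat=F-T_\ell^kF$. By \eqref{far} and Lemma \ref{Y}(i), $T_\ell^kF$ contributes at most $Ct^{(1-\kappa)(\sigma-\alpha)}$. Since $F$ is Lipschitz, $|D^iF^\flat|\leq C\ell^{1-i}$ for $i\geq1$. We apply Lemma \ref{chain} at the points $\Psi(y+jh)$. They lie within $Ct^\kappa\ell$ of each other, and $\Delta_h^{N'}\Psi=(0,\Delta_h^{N'}\psi)$. With \eqref{vsmall} we get
$$|\Delta_h^N(F^\flat\circ\Psi)|\leq C\big(t^\alpha A+t^\kappa A+t^{q\kappa}\big).$$
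This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose coordinates as in Section 4. Assume that $\psi\in C^\beta_{\tan}$ with $1\leq\beta<\sigma$. As $\psi$ is Lipschitz, $\|\Delta_h^2\psi\|_X\leq C$. Each application of Proposition \ref{step} raises the order of the increment and gains a factor $|h|^{\kappa'}$, until the power $\beta'$ is reached. So there is $N$ such that $\|\Delta_h^N\psi\|_{X(Q_r)}\leq C_r|h|^{\beta'}$ for all $r<\bar r$ and small $h$. By the characterisation of H\"older spaces through increments, $\psi\in C^{\beta''}_{\tan}$ for every $\beta''<\beta'$.

As $\alpha,\kappa\to0$, we have $\beta'\to(1-a)\beta+a\sigma$. Starting from $\beta=1$, we thus reach every exponent below $\sigma$. Letting $\gamma\to s$, we reach every exponent below $\sigma_*$. Since $\Gamma$ is the graph of $\psi(\cdot,0)$, the theorem follows.
\end{proof}

\section{Optimality of the exponent}

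We first show that additional regularity of $\Gamma$ forces additional regularity of $K_\infty*u$. Then we construct an example in which the latter fails.

\subsection{A necessary condition}

\begin{proposition}\label{necessary}
Assume that $\partial_n^iK\in C^\theta_{\rm loc}(\R^n\setminus\{0\})$ for all $i\geq0$. Let $0$ be a regular point with $\nu_n>0$, and let $\Gamma$ be $C^{\sigma'}$ near $0$ for some $\sigma'>\sigma_*$. Then there are $r_0,\kappa_0>0$ and $N\geq\sigma_*+2$ such that
$$|\Delta_h^N(K_\infty*u)(\bar x)|\leq C|h|^{\sigma_*-s+\kappa_0}$$
for all $\bar x\in\Gamma$ near $0$ and all small horizontal $h$.
\end{proposition}

\begin{proof}
Shrink $\bar r$ so that $\psi_0\in C^{\sigma'}$, and fix $\alpha$ as in \eqref{alpha}. Let $\sigma_1<\sigma_*$ be close to $\sigma_*$, to be chosen at the end. Choose $\sigma\in(\sigma_1,\sigma_*)$ and $\kappa$ with $(1-\kappa)(\sigma-\alpha)\geq\sigma_1-\alpha$.

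As $K$ is smooth in $x_n$, we can repeat the proof of Proposition \ref{step} with $J_R=K_R$ and $K_R^\sharp=0$. Then \eqref{Jder} holds with $R$ in place of $\ell_R$, and $|p_j-p_0|\leq Ct^aR$. Steps 4 and 5 disappear, and Step 3 gives
$$\|\cL v+\Delta_h^N(F\circ\Psi)\|_Y\leq C(t^aA+t^{qa}).$$
With Step 6, the conclusion of that proposition now holds with $\beta'=\sigma_1-\alpha$. By iteration, $A\leq Ct^{\sigma_1-\alpha}$ for some $N'$. Fix this $N'$, the half-cubes, $r_0$, and $N\geq\max\{qN',2k+2\sigma'\}$. By \eqref{vsmall} and \eqref{conj}, the functions $v=\Delta_h^N\psi$ and $V=\zeta_0vw_n$ satisfy
\begin{equation}\label{three}
\|v\|_X\leq Ct^{\sigma_1-\alpha},\qquad\|v\|_{L^\infty}\leq Ct^{\sigma_1},\qquad\|LV+\Delta_h^N(F\circ\Psi)\|_Y\leq Ct^{\sigma_1}.
\end{equation}
By the assumption on $\Gamma$, also $|v|\leq Ct^{\sigma'}$ on $\{y_n=0\}$.

Next we freeze the last variable of $F$. Fix $\bar x\in\Gamma$ near $0$, and let $F_i(x')=\partial_n^iF(x',\bar x_n)/i!$. The second bound in \eqref{far} holds for every $F_i$, since it can be applied with the kernel $\partial_n^iK_\infty$. For $|\Psi(y)-\bar x|\leq Ct^s$, Taylor's formula gives a finite expansion
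$$F(\Psi(y))=\sum_iF_i(y')\,(\psi(y)-\bar x_n)^i+O(t^{\sigma_1}).$$
Apply $\Delta_h^N$ and the Leibniz rule to a term with $i\geq1$. If at least $N/2$ increments fall on $F_i$, we get $O(t^{\sigma_1-s}t^s)$. Otherwise we get $O(t^{\sigma_1})$, because $\psi\in C^{\sigma_1}_{\tan}$. Hence
\begin{equation}\label{frozen}
\Delta_h^N(F\circ\Psi)(y)=\Delta_h^NF_0(y')+O(t^{\sigma_1})\qquad\text{for }|\Psi(y)-\bar x|\leq t^s.
\end{equation}

Now we rescale. Let $\nu$ be the normal at $\bar x$, let $b=\frac14\min\{\alpha,\sigma'-\sigma_*\}$ and $\delta=t^b$, and put
$$\tilde V(x)=t^{-\sigma_1-s}V(\bar x+tx),\qquad g(x')=-t^{s-\sigma_1}(\Delta_h^NF_0)(\bar x'+tx').$$
We check the hypotheses of Lemma \ref{halfspace}, up to a constant factor. By \eqref{far}, $|\nabla g|\leq C$. By \eqref{three} and $w_n\in C^s$, we have $|\tilde V|\leq C|x|^s$, and $\tilde V$ has bounded oscillation on unit balls. As $\Gamma$ is $C^2$, the rescaled free boundary lies within $Ct\delta^{-2}\leq\delta/2$ of $\{x\cdot\nu=0\}$ in $B_{2/\delta}$. If $\tilde d$ is the rescaled distance, then in $B_{1/\delta}$
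$$|\tilde V|\leq C\big(t^{\sigma'-\sigma_*}+\tilde d^{\,\alpha}\big)\tilde d^{\,s}\leq C(x\cdot\nu+\delta)_+^{s+\alpha}.$$
Finally, \eqref{three} and \eqref{frozen} give $|\int(L\tilde V-g)\zeta|\leq C(t^\alpha+t^s)\|\nabla\zeta\|_{L^\infty}$ for the test functions in that lemma.

We conclude that $|g(0)|\leq Ct^{bc_1}$, that is, $|\Delta_h^NF(\bar x)|\leq Ct^{\sigma_1-s+bc_1}$. The exponent $bc_1>0$ does not depend on $\sigma_1$, so we may take $\sigma_1>\sigma_*-bc_1/2$. The result follows, since $F-K_\infty*u=f-K_\infty*\varphi$ is smooth.
\end{proof}

\subsection{The counterexample}

We now write $x=(x_1,x'')$. Fix a smooth compact convex body $\Sigma\subset\{x_1\leq0\}$ whose face $\Sigma\cap\{x_1=0\}$ has nonempty relative interior. Fix a cut-off $0\leq\zeta_\Sigma\leq1$ which equals $1$ near $\Sigma$, and put
$$W_\Sigma=\zeta_\Sigma\dist(\cdot,\Sigma)^{1+s}.$$
This function is semiconvex and $C^{1+s}$.

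When $K$ is smooth, the fundamental solution $G$ of $L$ is positive, homogeneous of degree $2s-n$, and smooth away from $0$. Its Fourier transform is at most $C|\xi|^{-2s}$. Testing with Gaussians gives
\begin{equation}\label{green}
\int_{B_R(x)}G\leq CR^{2s},
\end{equation}
with $C$ depending only on $n,s,\lambda$. If moreover $\varphi\in C_c^\infty$ is positive somewhere, then $u=G*Lu>0$ and $Lu$ is supported in $\supp\varphi$. So
\begin{equation}\label{tail}
|D^iu(x)|\leq C_i|x|^{2s-n-i}\quad\text{for large }|x|.
\end{equation}

The building block is a solution with contact set $\Sigma$. For the fractional Laplacian, such solutions were constructed in \cite{FR21}.

\begin{lemma}\label{block}
Let $K\in C^\infty(\Sp)$ satisfy \eqref{K}. There is $U\geq0$, vanishing at infinity, such that $LU$ is supported in $\Sigma$ and positive in its interior, and $S=U-W_\Sigma$ is $C^\infty(\R^n)$.
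\end{lemma}

\begin{proof}
For smooth kernels and domains, $L$ maps $d^s$ times a smooth compactly supported function to a function which is smooth up to the boundary \cite{G15,AR20}. So $LW_\Sigma$ agrees outside $\Sigma$ with a function $g\in C^\infty(\R^n)$, whose derivatives are bounded. The continuous function $g_0=LW_\Sigma-g$ is supported in $\Sigma$. If $z\in\partial\Sigma$ has outer normal $\nu$, then for small $\xi>0$
$$\frac d{d\xi}LW_\Sigma(z-\xi\nu)=\int\partial_\nu W_\Sigma(y)\,K(z-\xi\nu-y)\,dy\geq c\,\xi^{-s}-C.$$
Hence $g_0>0$ at interior points of $\Sigma$ close to $\partial\Sigma$. Subtracting from $g$ a large bump supported inside $\Sigma$, we make $g_0$ positive in the whole interior. Let $U=G*g_0$. Then $S$ is bounded and $LS=-g$ in $\R^n$, so $S$ is smooth.
\end{proof}

Fix an even $\eta\in C_c^\infty(-1,1)$ with $\eta\geq0$ and $\eta=1$ on $[-\frac12,\frac12]$. For $\mu\geq2\sqrt n$ define
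$$P_\mu(y)=\eta\Big(\frac{\mu y_1}{|y''|}\Big)|y''|^{2-n-2s},\qquad H_\mu=\mu^{-2}\partial_{11}P_\mu.$$
The kernel $H_\mu$ is even, homogeneous of degree $-n-2s$ and smooth away from $0$. A derivative in $y''$ does not produce a factor $\mu$ in the bounds, so
\begin{equation}\label{Hmu}
|H_\mu|\leq C|y|^{-n-2s},\qquad\|\partial_n^iH_\mu\|_{C^\theta(B_2\setminus B_{1/2})}\leq C_i\,\mu^\theta.
\end{equation}
As in \eqref{dyadic}, the subscript $\infty$ denotes multiplication by $1-\chi(\cdot/r_0)$. This factor does not depend on $y_1$ in the set $\{|y_1|\leq|y''|/\mu\}$. Therefore
\begin{equation}\label{Hinf}
H_{\mu,\infty}=\mu^{-2}\partial_{11}P_{\mu,\infty},\qquad\|H_{\mu,\infty}\|_{L^1}\leq Cr_0^{-2s}\mu^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
We construct smooth kernels $K^j$ with $\frac12\leq K^j\leq2$ on $\Sp$, and obstacles $\varphi_j\in C_c^\infty$. We denote the operators by $L_j$ and the solutions by $u_j$. We start with $K^1=|y|^{-n-2s}$ and $\varphi_1=\zeta_\Sigma S$, where $S$ is given by Lemma \ref{block}. Since $U\geq\max\{S,0\}$, we have $u_1=U$. Let $(I_j)$ be a sequence of open intervals in which every interval with rational endpoints occurs infinitely often.

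At stage $j$ a number $\eps_j>0$ is given, with $\eps_1$ small. We will arrange that
\begin{equation}\label{close}
K^{j+1}=K^j+\eps_j\mu_j^{-\theta}H_{\mu_j},\qquad\|\varphi_{j+1}-\varphi_j\|_{C^{j+4}}+\|u_{j+1}-u_j\|_{L^\infty}\leq\eps_j,
\end{equation}
and then set $\eps_{j+1}=\min\{\eps_j/2,\mu_j^{-\theta-4}\}$. The frequency $\mu=\mu_j$ is chosen last. In Steps 1--3, constants may depend on all earlier choices, but not on $\mu$.

\emph{Step 1: a new flat face.} By \eqref{tail}, $|\partial_{11}u_j|$ has finite mass. We differentiate its projection on the $x_1$ axis, and find $a_j\in I_j$ with
\begin{equation}\label{lebesgue}
\int_{\{|x_1-a_j|\leq r\}}|\partial_{11}u_j|\leq Cr\qquad\text{for all }r>0.
\end{equation}
Take $U$ and $S$ from Lemma \ref{block} for the kernel $K^j$. Translate $\Sigma,\zeta_\Sigma,W_\Sigma,U,S$ by a vector $(a_j,p'')$ with $|p''|$ large, keeping their names. Let $0\leq\zeta\leq1$ be a cut-off which equals $1$ on $\supp\varphi_j$, with support disjoint from $\supp\zeta_\Sigma$. For $\tau>0$ put
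$$\tilde u=u_j+\tau U,\qquad\varphi_{j+1}=\varphi_j+\tau\zeta U+\zeta_\Sigma(u_j+\tau S)\in C_c^\infty.$$
Then
$$\tilde u-\varphi_{j+1}=\big((1-\zeta_\Sigma)u_j-\varphi_j\big)+\tau\big((1-\zeta)U-\zeta_\Sigma S\big).$$
Both brackets are nonnegative, and both vanish on $\{u_j=\varphi_j\}\cup\Sigma$. This set contains the support of $L_j\tilde u\geq0$. So $\tilde u$ solves \eqref{OP} for $L_j$ and $\varphi_{j+1}$. By \eqref{tail}, taking first $|p''|$ large and then $\tau$ small, we get $\|\varphi_{j+1}-\varphi_j\|_{C^{j+4}}+\|\tilde u-u_j\|_{L^\infty}\leq\eps_j/2$. We also make $\dist(\Sigma,B_j)>4\sqrt n$.

\emph{Step 2: the new kernel barely moves the solution.} We have
$$(L_{j+1}-L_j)\tilde u=-\eps_j\mu^{-\theta-2}\,P_\mu*\partial_{11}\tilde u.$$
By \eqref{morrey}, \eqref{tail} and $|P_\mu|\leq C|y|^{2-n-2s}$, this is at most $C\mu^{-2}\langle x\rangle^{2-n-2s}$ in absolute value. By \eqref{Hmu}, \eqref{tail} and $\tilde u\in C^{1+s}$, it is also at most $C\langle x\rangle^{-n}$. As $n\geq2$, for every $\vartheta\in(0,1)$ it is bounded by
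$$g=C\mu^{-2(1-\vartheta)}\langle x\rangle^{-2s-\vartheta(2-2s)}.$$
Let $G$ be the fundamental solution of $L_{j+1}$. The function $\tilde u+G*g$ is a supersolution for $L_{j+1}$ above $\varphi_{j+1}$. The function $\tilde u-G*g$ is a subsolution wherever it exceeds $\varphi_{j+1}$. By the comparison principle and \eqref{green}, with $\vartheta$ small,
\begin{equation}\label{stable}
\|u_{j+1}-\tilde u\|_{L^\infty}\leq\|G*g\|_{L^\infty}\leq C\mu^{-2(1-\vartheta)}=o(\mu^{-1-s})\qquad\text{as }\mu\to\infty.
\end{equation}
In particular \eqref{close} holds for large $\mu$.

\emph{Step 3: the lower bound.} Let $B^*$ be a ball which contains $B_j$ and $\supp\zeta_\Sigma$, and outside which \eqref{tail} holds for $\tilde u$. Put $t=2\operatorname{diam}(B^*)/\mu$ and $h=-te_1$. Consider
\begin{equation}\label{range}
x\in B_j\cap\{x_1=a_j\},\qquad1/j\leq r_0\leq1,\qquad\sigma_*+2\leq N\leq j.
\end{equation}
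All estimates below are uniform in these parameters. For $0\leq i\leq N$ let
$$\mathcal I_i=\int P_{\mu,\infty}(x+ih-z)\,\partial_{11}\tilde u(z)\,dz,\qquad\tilde u=u_j+\tau S+\tau W_\Sigma.$$
By \eqref{tail}, the points $z\notin B^*$ contribute $O(\mu^{-1})$. For $z\in B^*$ the kernel is bounded and nonnegative, and it vanishes unless $|z_1-a_j+it|\leq t/2$. So $S$ contributes $O(\mu^{-1})$, and so does $u_j$, by \eqref{lebesgue}. It remains to consider $W_\Sigma$.

Near the relative interior of the face we have $W_\Sigma=(z_1-a_j)_+^{1+s}$, and the kernel for $i=0$ is at least $c$ when $|z_1-a_j|\leq1/\mu$. Since $\partial_{11}W_\Sigma\geq-C$ everywhere, $\mathcal I_0\geq c\mu^{-s}$ for large $\mu$.

Let now $i\geq1$, so that $a_j-(N+1)t\leq z_1\leq a_j-t/2$. On each line parallel to $e_1$, the integral of $|\partial_{11}W_\Sigma|$ over this interval is at most $Ct^s$. If the line crosses the relative interior of the face, the integral vanishes for small $t$. If the line misses the face, it is $O(t)$. The remaining lines form a null set. By dominated convergence, $\mathcal I_i=o(\mu^{-s})$.

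By \eqref{Hinf}, we conclude that $|\Delta_h^N(H_{\mu,\infty}*\tilde u)(x)|\geq c\mu^{-2-s}$. By \eqref{Hinf} and \eqref{stable}, the same holds with $u_{j+1}$ in place of $\tilde u$. Since $K^j$ is smooth, $\Delta_h^N(K^j_\infty*u_{j+1})=O(\mu^{-N})$. Hence
$$|\Delta_h^N(K^{j+1}_\infty*u_{j+1})(x)|\geq c\,\mu^{-2-s-\theta}=c\,\mu^{s-\sigma_*}.$$
All later stages together change $u_{j+1}$, and $K^{j+1}$ on the sphere, by at most $C\eps_{j+1}\leq C\mu^{-\theta-4}$. So we can fix $\mu_j$ large enough that $t_j\leq1/j$ and the limits $K=\lim K^j$, $u=\lim u_j$ satisfy
\begin{equation}\label{lower}
|\Delta_{-t_je_1}^N(K_\infty*u)(x)|\geq t_j^{\sigma_*-s+1/j}\qquad\text{in the range \eqref{range}}.
\end{equation}

\emph{Step 4: the limit.} By \eqref{Hmu} and \eqref{close}, $K$ satisfies \eqref{K}, and $\partial_n^iK\in C^\theta_{\rm loc}(\R^n\setminus\{0\})$ for all $i\geq0$. The function $\varphi=\lim\varphi_j$ is a smooth obstacle. By the uniform bounds \eqref{basic}, $u$ solves \eqref{OP} for $K$ and $\varphi$.

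We claim that, for $\eps_1$ small, $u$ has a regular point with $\nu_n>0$. Let $z_0$ be a point of the original body $\Sigma$ with outer normal $e_n$. For $u_1$, the expansion \eqref{expansion} holds at $z_0$ with $c_{z_0}=1$ and $\nu_{z_0}=e_n$. As $\eps_1\to0$, uniformly in $j$, we have $u_j-\varphi_j\to u_1-\varphi_1$ in $L^\infty$ and $L_ju_j\to L_1u_1$ in distributions. Every ball around $z_0$ contains points where $L_1u_1>0$ and points where $u_1>\varphi_1$. Hence $u_j$ has a free boundary point $z_j$, which tends to $z_0$ as $\eps_1\to0$. Since the constant in \eqref{expansion} is uniform, also $c_{z_j}\to1$ and $\nu_{z_j}\to e_n$. Fix $\eps_1$ so that $|z_j-z_0|\leq1$, $c_{z_j}\geq\frac12$ and $\nu_{z_j}\cdot e_n\geq\frac12$ for all $j$. Letting $j\to\infty$ in \eqref{expansion} along a subsequence, we obtain a regular point $z$ of $u$ with $\nu_n\geq\frac12$.

Near $z$ the free boundary is a graph over $x'$. So every neighbourhood of $z$ contains, for infinitely many $j$, a point of $\Gamma\cap\{x_1=a_j\}$. Suppose that $\Gamma$ were $C^{\sigma'}$ near $z$ with $\sigma'>\sigma_*$. Then Proposition \ref{necessary} and \eqref{lower} would give $t_j^{1/j}\leq Ct_j^{\kappa_0}$ for infinitely many $j$. This is impossible, since $t_j\to0$.
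\end{proof}

\appendix
\section{}

The first lemma is a chain rule for increments. For a finite sequence we write $\Delta p_j=p_{j+1}-p_j$.

\begin{lemma}\label{chain}
Let $q\geq2$, $N\geq qN'$ and $\eps\leq1$. Let $p_0,\dots,p_N$ be points of a Euclidean space with $|p_j-p_0|\leq\eps\ell$. Assume that $|D^iG|\leq A\ell^{1-i}$ on their convex hull, for $2\leq i\leq q$. Then
$$\Big|\sum_{j=0}^N(-1)^{N-j}\binom NjG(p_j)-DG(p_0)\,\Delta^Np_0\Big|\leq CA\Big(\eps\max_{j\leq N-N'}|\Delta^{N'}p_j|+\eps^q\ell\Big).$$
\end{lemma}

\begin{proof}
Expand $G$ at $p_0$ up to order $q-1$. The remainder is $O(A\eps^q\ell)$. The constant term is annihilated, and the linear term gives $DG(p_0)\Delta^Np_0$. To the term of degree $i\in[2,q-1]$ we apply the Leibniz rule for increments. In each product, one factor carries at least $N/i\geq N'$ increments, and each of the others is at most $C\eps\ell$. So this term is at most $CA\eps^{i-1}\max_j|\Delta^{N'}p_j|$.
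\end{proof}

The second lemma concerns solutions in a half-space whose right-hand side does not depend on $x_n$. It says quantitatively that they cannot vanish faster than $d^s$, unless the right-hand side is zero.

\begin{lemma}\label{halfspace}
Let $0<\alpha<\min\{s,1-s\}$, let $\nu\in\Sp$ with $\nu_n\geq c_0>0$, and let $\delta>0$ be small. Let $V$ be continuous, with $|V|\leq\langle x\rangle^s$ and oscillation at most $1$ on every unit ball, and assume
$$|V|\leq(x\cdot\nu+\delta)_+^{s+\alpha}\quad\text{in }B_{1/\delta}.$$
Let $g=g(x')$ satisfy $|\nabla g|\leq1$. Assume that $|\int(LV-g)\zeta|\leq\delta\|\nabla\zeta\|_{L^\infty}$ for all $\zeta\in C_c^\infty(B_r(x))$ with $r\leq1$, $|x|\leq1/\delta$ and $x\cdot\nu\geq2r+\delta$.

Then $|g(0)|\leq C\delta^{c_1}$, where $c_1>0$ depends only on $n,s,\alpha$.
\end{lemma}

\begin{proof}
Put $\eps=\delta^{1/(n+12+3/s)}$ and $R=\eps^{-1-3/s}$. Then $4R\leq1/\delta$ and $\delta\eps^{-n-2}R^{2s}\leq1$. Let $V_\eps=V*\varrho_\eps$ and $P=\partial_nV_\eps$. We have $|P|\leq C/\eps$ in $\R^n$. Since $g$ does not depend on $x_n$, in $B_{2R}$ we have
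$$P=0\ \text{ if }x\cdot\nu\leq-2\eps,\qquad|P|\leq C\eps^{s+\alpha-1}\ \text{ if }x\cdot\nu\leq3\eps,\qquad|LP|\leq C\delta\eps^{-n-2}\ \text{ if }x\cdot\nu>3\eps.$$

The function $(x\cdot\nu)_+^s$ is $L$-harmonic where it is positive, and hence so is $(x\cdot\nu)_+^{s-1}$. Consider the two functions $\pm P-C\eps^\alpha(x\cdot\nu+3\eps)_+^{s-1}$. They are at most $C/\eps$ everywhere, and nonpositive in $B_{2R}\cap\{x\cdot\nu\leq3\eps\}$. In the rest of $B_{2R}$ they are subsolutions with right-hand side $C\delta\eps^{-n-2}$. By comparison and the $C^s$ boundary estimate at scale $R$, they are at most $C\eps^{-1}(\langle x\rangle/R)^s$ in $B_R$. Thus
$$|\partial_nV_\eps|\leq C\eps^\alpha(x\cdot\nu+3\eps)_+^{s-1}+C\eps^2\quad\text{in }B_{1/\eps}.$$
Integrating in $x_n$ gives $|V_\eps|\leq C\eps^\alpha\langle x\rangle^s$ in $B_{c/\eps}$. With the growth bound outside this ball,
$$\int|V_\eps|\langle x\rangle^{-n-2s}dx\leq C\eps^\alpha.$$

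Finally, test the equation with $\varrho_\eps*\varrho_r(\cdot-3e_n/c_0)$, where $r=\eps^{\alpha/(n+3)}$. We obtain
$$|g(0)|\leq Cr+C\delta r^{-n-1}+Cr^{-n-2}\eps^\alpha\leq Cr.\qedhere$$
\end{proof}

\end{document}
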